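\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\eA}{\mathcal A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}

\title[Eisenstein series and the $L$-function of a parabolic subgroup]
{On the Eisenstein series and the $L$-function associated to a parabolic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

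\begin{document}

\begin{abstract}
Let $P$ be a parabolic subgroup of a reductive group $G$ over a number field, with Levi
factor $M$. We prove that the Eisenstein series induced from an arbitrary square-integrable
automorphic form on $M$ has finitely many singular hyperplanes in the positive chamber, and
that all of them are real. For split $G$ and maximal $P$ we then consider the $L$-function
attached to the monoid $\overline M\subset\overline{G/U(P)}$ and to any cuspidal
representation of $M$, generic or not. We prove that it satisfies a functional equation, with
the expected gamma factors, if and only if it is holomorphic in some left half-plane. At full
level, the functional equation follows from the Riemann hypothesis. No Whittaker models are
used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

\subsubsection{}
Let $P$ be a parabolic subgroup of a connected reductive group $G$, with unipotent radical
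$U(P)$ and Levi factor $M$. J.~Wang \cite{Wang} showed that the closure $\overline M$ of $M$ in
the affine closure $\overline{G/U(P)}$ is a normal reductive monoid, and computed its cone. He
was motivated by the compactified Eisenstein series of \cite{BG} and by the $L$-function
attached to $\overline M$ in the manner of \cite{BNS}.

Suppose that $G$ is split and $P$ is maximal. The dual group $\check M$ acts on the dual
nilradical $\check\fu=r_1\oplus\dots\oplus r_m$, and Wang's computation shows that the cone of
coweights of $\overline M$ is spanned by the weights of $r_1$. So the $L$-function in question
is $L(s,\pi,r_1)$. The program of Braverman and Kazhdan \cite{BK1,BK2} predicts its functional
equation for \emph{every} cuspidal representation $\pi$ of $M$, as a consequence of Poisson
summation on spaces such as $\overline M$ and $\overline{G/U(P)}$. Sums over the rational
points of $G/U(P)$ decompose under $M$ into Eisenstein series. In this article we study both
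the Eisenstein series and the $L$-function over a number field.

\subsubsection{}
Our first result (Theorem~\ref{thm:real} and Corollary~\ref{cor:real}) concerns Eisenstein
series induced from the whole discrete spectrum of $M$. For any $G$ and $P$, and with
arbitrary ramification, \emph{the singular hyperplanes that meet the positive chamber are real
and finite in number}.

For cuspidal data this is due to Langlands (see \cite[\S IV.3]{MW}). For residual data the
intertwining operators in the constant term involve cuspidal operators at points with negative
real part, where non-real poles do occur. The assertion is that all such poles cancel, whether
their origin is local or global. Poles have been determined explicitly for various families,
for instance in \cite{KR,HS,Brenner,Hegde}, but we know of no general statement. Our proof
compares the real and imaginary parts of a leading exponent. The idea of ordering exponents by
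the length of their dominant parts comes from the Langlands classification and from Franke's
filtration \cite{Franke}.

\subsubsection{}
Langlands \cite{Euler} obtained the meromorphic continuation of $L(s,\pi,r_j)$ from constant
terms. Shahidi \cite{Shahidi} obtained the functional equation from Whittaker coefficients, so
his method requires $\pi$ to be generic (see also the survey \cite{Lapid}). For many groups of
classical type this restriction can be removed by functorial transfer or by the doubling method
\cite{CFK}. No such method is available, for example, for the $L$-functions of degrees $27$ and
$56$ on $E_6$ and $E_7$.

Our second result (Theorem~\ref{thm:FE}) is that for every $L$-function of this kind and every
cuspidal $\pi$, \emph{the functional equation is equivalent to holomorphy in a left
half-plane}. It suffices to check holomorphy in one vertical strip of width $1$, far to the
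left. The factors at the ramified primes are produced by the proof. When $\pi$ is unramified at
all finite places, the Riemann hypothesis implies the functional equation
(Corollary~\ref{cor:RH}). The point is that the constant term alone determines the functional
equation up to a periodic function.

\subsubsection{}
The first result gives information about the hypothesis of the second, because an Eisenstein
series with residual data on a larger group sees $L(s,\pi,r_1)$ to the left of the imaginary
axis. (Residual representations and poles of $L$-functions are also studied together in
\cite{MWGL}.) For $\GL_n$ one reaches the whole plane. For $E_6$, working inside $E_8$, we reach
$\re s>-1/2$ away from the zeros of two other $L$-functions. This falls short of an
unconditional functional equation for non-generic representations of $E_6$ and $E_7$, which we
do not prove.

\subsection{Contents}
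In \S\ref{sect:recall} we state the known results on exponents, Eisenstein series and
intertwining operators that we use.

\medskip

In \S\ref{sect:real} we prove the theorem on singular hyperplanes and deduce its consequence for
quotients of $L$-functions.

\medskip

In \S\ref{sect:FE} we prove the criterion for the functional equation. This proof is
independent of \S\ref{sect:real}. The two results are combined in \S\ref{sect:larger}.

\subsection{Conventions}
Let $F$ be a number field with adele ring $\bbA$, and let $G$ be a connected reductive group
over $F$. We fix a minimal parabolic subgroup $P_0$, a Levi subgroup of it, and a maximal
compact subgroup $K\subset G(\bbA)$ in good position. Parabolic subgroups contain $P_0$ unless
we say otherwise. Automorphic forms are $K$-finite.

\subsubsection{Parabolic subgroups}
Write $Q=M_QU(Q)$ for the Levi decomposition of a parabolic subgroup. Let $A_Q$ be the identity
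component of the real points of the maximal $\bbQ$-split central torus of
$\mathrm{Res}_{F/\bbQ}M_Q$, so that $M_Q(\bbA)=A_Q\times M_Q(\bbA)^1$. Put
$\fa_Q=\Hom(A_Q/A_G,\bbR_{>0})$ and $\fa=\fa_{P_0}$.

The simple roots form a basis $\Delta$ of $\fa$. Let $\Delta_Q\subset\Delta$ be the simple roots
of $M_Q$, and let $W_Q\subset W$ be the relative Weyl groups of $M_Q$ and $G$. Fix a
$W$-invariant inner product on $\fa$ and extend it bilinearly to $\fa_\bbC$. Then $\fa_Q$
identifies with $\Delta_Q^\perp$, and restriction to $A_Q$ becomes the orthogonal projection
$x\mapsto x_Q$.

\subsubsection{Chambers}
We write $x\ge y$ if $x-y$ is a non-negative real combination of $\Delta$. We call $x$ dominant
if $(x,\alpha)\ge0$ for all $\alpha\in\Delta$. The \emph{positive chamber} of $P$ is
\[ \fa_P^+=\{x\in\fa_P\mid (x,\alpha)>0\text{ for all }\alpha\in\Delta\setminus\Delta_P\}. \]
The stabilizer in $W$ of any point of $\fa_P^+$ is $W_P$.

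\section{Recollections on Eisenstein series}\label{sect:recall}

\subsection{The dominant cone}
Distinct simple roots have non-positive inner product, so the inverse of the Gram matrix of any
$\Delta_Q$ has non-negative entries. It follows that $\alpha_Q-\alpha$ is a non-negative
combination of $\Delta_Q$ for $\alpha\in\Delta\setminus\Delta_Q$. We have the standard
inequalities
\begin{equation}\label{eqn:order}
\begin{gathered}
 x\le y\ \Longrightarrow\ x_Q\le y_Q,\\
 x\text{ dominant}\ \Longrightarrow\ x_Q\le x\ \text{ and }\ wx\le x\text{ for all }w\in W.
\end{gathered}
\end{equation}
Let $x^+$ denote the dominant vector closest to $x\in\fa$. The following lemma is due to
Langlands.

\begin{lem}\label{lem:retract}
If $x\in\fa_R$, then $x\le x^+$, and $x^+=x_Q$ for some $Q\supset R$.
\end{lem}
\begin{proof}
Since $x^+$ is the closest point of a convex cone, $x^+-x$ lies in the dual cone and is
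orthogonal to $x^+$. Hence $x^+-x=\sum_{\alpha\in\Delta_Q}c_\alpha\alpha$ with $c_\alpha\ge0$,
where $\Delta_Q$ is the set of simple roots orthogonal to $x^+$. Thus $x^+=x_Q$. A root
$\beta\in\Delta_R\setminus\Delta_Q$ would satisfy $0<(x^+,\beta)=(x^+-x,\beta)\le0$. So
$R\subset Q$.
\end{proof}

\subsection{Exponents}
Let $\eA_Q$ be the space of automorphic forms on $A_GU(Q)(\bbA)M_Q(F)\backslash G(\bbA)$. The
group $A_Q$ acts on it by left translation, normalized by the square root of the modulus
character. Let $\eA_{Q,\chi}$, for $\chi\in\fa_{Q,\bbC}$, be the generalized eigenspaces.

For $\psi\in\eA_P$ and $Q\subset P$, let $\psi_Q$ be the constant term and $\psi_{Q,\chi}$ its
component in $\eA_{Q,\chi}$. We call $\chi$ an \emph{exponent} of $\psi$ along $Q$ if
$\psi_{Q,\chi}\ne0$. It is a \emph{cuspidal exponent} if the cuspidal projection of
$\psi_{Q,\chi}$ is nonzero. There are finitely many exponents. By transitivity of constant
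terms, if $\xi$ is an exponent along $R\subset Q$, then $\xi_Q$ is an exponent along $Q$.

We use three results of Langlands.

\begin{thm}\label{thm:Langlands}
Let $\phi\in\eA_{Q,\chi}$.

(i) If $\phi\ne0$, then $\phi$ has a cuspidal exponent along some $R\subset Q$.

(ii) The functions $m\mapsto\phi(amk)$, for $a\in A_Q$ and $k\in K$, are square-integrable on
$M_Q(F)\backslash M_Q(\bbA)^1$ if and only if every cuspidal exponent $\xi$ of $\phi$, along
every $R\subset Q$, satisfies
\[ \re(\xi-\chi)=-\sum_{\alpha\in\Delta_Q\setminus\Delta_R}c_\alpha\,\alpha_R
   \quad\text{with all }c_\alpha>0 . \]

(iii) If the conditions in (ii) hold, then $\xi-\chi$ is real for every such $\xi$.
\end{thm}

For (i) and (ii) see \cite[I.3.7, I.4.11]{MW}. Statement (iii) is part of the description of
the discrete spectrum by residues of cuspidal Eisenstein series at real points; see
\cite[\S7]{Langlands} and \cite[\S\S V.3, VI.1]{MW}.

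\subsection{Eisenstein series}\label{sect:Eis}
Fix $P=MU(P)$. Let $\eA^2_P$ be the space of $\varphi\in\eA_P$ that are invariant under the
normalized action of $A_P$ and are square-integrable in the above sense. For
$\lambda\in\fa_{P,\bbC}$ let $\varphi_\lambda$ be the twist of $\varphi$ by $\lambda$. The series
\[ E(\varphi,\lambda)(g)=\sum_{\gamma\in P(F)\backslash G(F)}\varphi_\lambda(\gamma g) \]
converges when $\re\lambda$ is deep enough in $\fa_P^+$. It continues to a meromorphic family of
automorphic forms. Its singular locus is a locally finite union of hyperplanes
$(\lambda,\alpha)=c$, where $\alpha$ is a root in $U(P)$ and $c\in\bbC$
\cite[Theorem 2.3]{BL}. Such a hyperplane is called \emph{real} if $c\in\bbR$.

\subsubsection{Constant terms}
By \cite[\S6]{BL} we have
\begin{equation}\label{eqn:CT}
 E(\varphi,\lambda)_Q=\sum_w E^Q\bigl(M(w,\lambda)\varphi_{P_w},\,w\lambda\bigr).
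\end{equation}
Here $w$ runs over the shortest representatives of $W_Q\backslash W/W_P$, the parabolic
$P_w\subset P$ has Levi subgroup $M\cap w^{-1}M_Qw$, the operator $M(w,\lambda)$ is the standard
intertwining operator, and $E^Q$ is an Eisenstein series for $M_Q$. Each summand is meromorphic.
Its cuspidal projection vanishes unless $w^{-1}M_Qw\subset M$. In that case no summation is
involved in $E^Q$, and the cuspidal projection is obtained by replacing $\varphi_{P_w}$ with its
cuspidal projection.

\subsection{Intertwining operators and $L$-functions}\label{sect:local}
In this subsection $G$ is split and $P$ is maximal. Let $\varpi\in\fa_P$ be the fundamental
weight. It grades the dual nilradical as $\check\fu=r_1\oplus\dots\oplus r_m$.

Let $\sigma=\otimes\sigma_v$ be an irreducible unitary representation in the discrete spectrum
of $M$. Let $S$ be a finite set of \emph{finite} places containing all those at which $\sigma$
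is ramified. We write $L^S(s,\sigma,r_j)$ for the Euler product over the finite places outside
$S$, and
\[ \Lambda^S(s,\sigma,r_j)=L^S(s,\sigma,r_j)\prod_{v\mid\infty}L(s,\sigma_v,r_j). \]
These products converge absolutely for $\re s\gg0$ and continue meromorphically to $\bbC$
\cite{Euler}.

Let $J(s)=\otimes J_v(s)$ be the standard intertwining operator at $s\varpi$, from the
representation induced from $P$ to the one induced from the opposite parabolic. Let
$J^-(s)=\otimes J_v^-(s)$ be the operator in the other direction.

\subsubsection{Global facts}\label{sect:global}
We have $J^-(s)J(s)=1$. We label the $r_j$, as opposed to their duals, so that the finite places
outside $S$ contribute the following scalars to $J(s)$ and $J^-(s)$ on spherical vectors
\cite{Euler}:
\begin{equation}\label{eqn:GK}
 \prod_{j=1}^m\frac{L^S(js,\sigma,r_j)}{L^S(1+js,\sigma,r_j)},\qquad
 \prod_{j=1}^m\frac{L^S(-js,\sigma,r_j^\vee)}{L^S(1-js,\sigma,r_j^\vee)} .
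\end{equation}
If $\sigma$ is cuspidal, then the $K$-finite matrix coefficients of $J(s)$ are meromorphic
functions of finite order \cite[\S5]{Muller}.

\subsubsection{Local facts}\label{sect:localfacts}
We need the following three statements.

(a) For every $v$ and every $s_0$, some $K_v$-finite matrix coefficient of $J_v(s)$ does not
vanish at $s_0$ (it may have a pole there). One sees this by applying $J_v(s)$ to sections with
compact support in the open Bruhat cell; at archimedean places one also uses the density of
$K_v$-finite vectors.

(b) Let $v$ be archimedean. Divide $J_v(s)$ and $J_v^-(s)$ by the local analogs of the
quotients \eqref{eqn:GK}. The resulting operators have $K_v$-finite matrix coefficients that are
rational in $s$, and their composition is a nonzero constant
\cite[Theorem 2.1 and \S3]{Arthur}.

(c) Let $v$ be finite, with residue field of order $q_v$. The matrix coefficients of $J_v(s)$ are
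rational in $q_v^{-s/N}$ for some $N\ge1$, and $J_v^-(s)J_v(s)=\mu_v(s)^{-1}$ is a scalar. The
function $\mu_v$ is rational in $q_v^{-s}$, because the shift $s\mapsto s+2\pi i/\log q_v$ twists
by a character of $G(F_v)$. It has finite nonzero limits as $\re s\to\pm\infty$. Indeed, it is a
product of rank one functions attached to the supercuspidal support of $\sigma_v$
\cite[\S\S IV.3, V.2]{Waldspurger}, and for these the assertion is read off from Silberger's
formula \cite[Theorem 1.6]{Silberger}.

\section{Singularities in the positive chamber}\label{sect:real}

\subsection{The main statement}
Let $G$ be arbitrary and let $P$ be a proper parabolic subgroup.

\begin{thm}\label{thm:real}
Let $\varphi\in\eA_P^2$. Then $E(\varphi,\lambda)$ is holomorphic at every point
$\lambda=x\pm iy$ with $x,y\in\fa_P^+$.
\end{thm}

\begin{cor}\label{cor:real}
The singular hyperplanes of $E(\varphi,\lambda)$ that meet the tube $\re\lambda\in\fa_P^+$ are
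real and finite in number.
\end{cor}
\begin{proof}
Let $(\lambda,\alpha)=c$ be such a hyperplane, with $\alpha$ a root in $U(P)$. Then $\re c>0$.
For each $\alpha$ fix $x_\alpha\in\fa_P^+$ with $(x_\alpha,\alpha)=1$. The hyperplane contains
$c\,x_\alpha$, so $c$ is real by the theorem. There is a constant $C$ such that the series
converges near $t\,x_\alpha$ for all $t>C$. Hence the hyperplane meets the compact segment
$[0,C]\,x_\alpha$, and finiteness follows from local finiteness.
\end{proof}

\subsection{Leading exponents}
We prove the theorem by comparing two constraints on the exponents of a residue. The first holds
for all automorphic forms.

\begin{prop}\label{prop:leading}
Let $\psi\in\eA_G$ be nonzero. Then there exist $R\subset Q$ and a cuspidal exponent $\xi$ of
$\psi$ along $R$ such that $\re\xi_Q$ is dominant and $\im\xi\in\fa_Q$.
\end{prop}
\begin{proof}
Consider the pairs $(Q,\chi)$ in which $\chi$ is an exponent of $\psi$ along $Q$ and $\re\chi$
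is dominant. They form a finite set, which contains $(G,0)$. Choose a pair with $|\re\chi|$
maximal and, subject to this, with $Q$ minimal. Put $\eta=\re\chi$. We claim that
$\psi_{Q,\chi}$ satisfies the conditions of Theorem~\ref{thm:Langlands}(ii).

Let $\xi$ be a cuspidal exponent of $\psi_{Q,\chi}$ along $R\subset Q$, and put $x=\re\xi$. Then
$\xi$ is also a cuspidal exponent of $\psi$, and $x_Q=\eta$. By Lemma~\ref{lem:retract} we have
$x^+=\re\xi_{Q'}$ for some $Q'\supset R$. Thus $(Q',\xi_{Q'})$ is one of our pairs, and
$|x^+|\le|\eta|$. On the other hand $x^+\ge x$ and $\eta$ is dominant, so
\[ (x^+,\eta)\ge(x,\eta)=|\eta|^2 . \]
These two inequalities give $|x^+-\eta|^2\le0$. Hence $x^+=\eta=x_Q$, and therefore
\[ \eta-x=\sum_{\alpha\in\Delta_Q}c_\alpha\alpha,\qquad c_\alpha\ge0 . \]
Suppose that $c_\beta=0$ for some $\beta\in\Delta_Q\setminus\Delta_R$. Define $Q''\supset R$ by
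$\Delta_{Q''}=\Delta_Q\setminus\{\beta\}$. Then $x_{Q''}=\eta$, so the pair $(Q'',\xi_{Q''})$
contradicts the minimality of $Q$. Thus $c_\beta>0$ for all such $\beta$. Projecting the last
displayed equation to $\fa_R$ proves the claim.

By Theorem~\ref{thm:Langlands}(i) there is at least one $\xi$ as above. By part (iii) it
satisfies $\im\xi=\im\chi\in\fa_Q$.
\end{proof}

The second constraint says that the inducing form itself does not contribute to a pole.

\begin{lem}\label{lem:Laurent}
Let $\varphi\in\eA_P^2$. Suppose that the restriction of $E(\varphi,\lambda)$ to a complex line
is meromorphic and has a pole at $\lambda_0$. Let $\psi$ be the leading Laurent coefficient.
Then every cuspidal exponent of $\psi$ has the form $w(\nu+\lambda_0)$, where
\[ w\in W\setminus W_P,\qquad \nu\in\fa,\qquad \nu_P=0,\qquad w\nu\le0 . \]
\end{lem}
\begin{proof}
Constant terms and cuspidal projections commute with taking Laurent coefficients. Apply the
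cuspidal projection to \eqref{eqn:CT}. The Laurent coefficients of the summand indexed by $w$ lie
in the sum of the spaces $\eA_{Q,w(\nu+\lambda_0)}$, where $\nu$ runs over the cuspidal exponents
of $\varphi$ along $P_w$. The summand with $w=1$ is either zero or the twist by $\lambda$ of the
cuspidal projection of $\varphi_Q$. It is entire, so it does not contribute to $\psi$. All other
$w$ in \eqref{eqn:CT} lie outside $W_P$.

By Theorem~\ref{thm:Langlands}(ii) and (iii), each $\nu$ is real and is a non-positive
combination of $\Delta_P$. In particular $\nu_P=0$. Since $w$ is the shortest element of its
double coset, it sends $\Delta_P$ to positive roots. Hence $w\nu\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Suppose that the theorem fails. The points in question form an open set, so one of them, say
$\lambda_0=x\pm iy$, is a general point of a singular hyperplane. The restriction of
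$E(\varphi,\lambda)$ to a transversal line then has a pole at $\lambda_0$. Its leading
coefficient $\psi$ is a nonzero automorphic form.

Choose $Q$ and $\xi$ as in Proposition~\ref{prop:leading}, and let $\eta=\re\xi_Q$, which is
dominant. Write $\xi=w(\nu+\lambda_0)$ as in Lemma~\ref{lem:Laurent}. Since $\im\xi=\pm wy$ lies
in $\fa_Q$ and $\nu$ is orthogonal to $\fa_P$, we have
\begin{equation}\label{eqn:balance}
 (\eta,wy)=(\re\xi,wy)=(\nu+x,y)=(x,y).
\end{equation}
On the other hand $\re\xi=w\nu+wx\le x$. By \eqref{eqn:order} this gives $\eta\le x_Q\le x$, and
we also have $wy\le y$. As $\eta$ and $y$ are dominant,
\[ (\eta,wy)\le(\eta,y)\le(x,y). \]
By \eqref{eqn:balance}, both inequalities are equalities.

The second equality says that $x-\eta\ge0$ is orthogonal to $y\in\fa_P^+$. So $x-\eta$ is a
non-negative combination of $\Delta_P$. Therefore
\[ (\eta,\beta)\ge(x,\beta)>0\qquad\text{for all }\beta\in\Delta\setminus\Delta_P . \]
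The first equality says that $y-wy\ge0$ is orthogonal to $\eta$. So $y-wy$ is a combination of
$\Delta_P$, and is orthogonal to $y$. Thus $|y-wy|^2=2(y,y-wy)=0$. This means that $w\in W_P$,
contrary to Lemma~\ref{lem:Laurent}.
\end{proof}

\subsection{Quotients of $L$-functions}
We return to the setting of \S\ref{sect:local}, and assume that $\sigma$ is trivial on $A_P$.

\begin{cor}\label{cor:quotient}
The operator $J(s)$ and the function
\[ \prod_{j=1}^m\frac{L^S(js,\sigma,r_j)}{L^S(1+js,\sigma,r_j)} \]
are holomorphic at every non-real $s$ with $\re s>0$. If $m=1$, the same holds for
$L^S(s,\sigma,r_1)$.
\end{cor}
\begin{proof}
Let $P'$ be the standard parabolic conjugate to the opposite of $P$. Let $w_P\ne1$ be the element
of $W$ with $w_P\Delta_P=\Delta_{P'}$. Up to translation by $w_P$, the operator $J(s)$ gives the
summand indexed by $w_P$ in \eqref{eqn:CT} for $Q=P'$ and $\lambda=s\varpi$. This summand is an
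eigenvector of $A_{P'}$ with exponent $s\,w_P\varpi$. The other summands have exponents
$(w\nu+s\,w\varpi)_{P'}$, with $\nu$ real and $w\varpi\ne w_P\varpi$. Since
$|w\varpi|=|w_P\varpi|$, we also have $(w\varpi)_{P'}\ne w_P\varpi$.

Fix a non-real $s_0$ with $\re s_0>0$. Comparing imaginary parts, we see that at $s_0$ the other
exponents differ from $s_0w_P\varpi$. So there is a polynomial in the infinitesimal generator of
$A_{P'}/A_G$, depending holomorphically on $s$ near $s_0$, that kills the other summands and acts
by $1$ on this one. By Theorem~\ref{thm:real}, the operator $J(s)$ is holomorphic at $s_0$. The
statement about the product now follows from \eqref{eqn:GK} and \S\ref{sect:localfacts}(a).

If $m=1$, multiply the quotients at $s,s+1,\dots,s+n-1$, where $n$ is so large that
$L^S(s+n,\sigma,r_1)$ converges absolutely.
\end{proof}

\section{Relation to the functional equation}\label{sect:FE}

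In this section $G$ is split, $P$ is maximal, and $\pi$ is an arbitrary unitary cuspidal
representation of $M(\bbA)$. Let $S$ be as in \S\ref{sect:local}. The letter $p$ runs over the
rational primes that lie below a place of $S$.

\subsection{The criterion}
Let $r$ be one of $r_1,\dots,r_m$, and put
\[ \Lambda(s)=\Lambda^S(s,\pi,r),\qquad \Lambda^\vee(s)=\Lambda^S(s,\pi,r^\vee). \]
These functions include the archimedean factors.

\begin{thm}\label{thm:FE}
(i) The function $\Lambda$ is holomorphic in some left half-plane if and only if there exist
$\epsilon\in\bbC^\times$, $A>0$ and nonzero rational functions $\gamma_p$ such that
\begin{equation}\label{eqn:FE}
 \Lambda(s)=\epsilon\,A^s\prod_p\gamma_p(p^{-s})\cdot\Lambda^\vee(1-s).
\end{equation}

(ii) The function $\Lambda$ has finitely many poles in each strip $a\le\re s<a+1$ with $a\ll0$
if and only if \eqref{eqn:FE} holds with an additional factor
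\begin{equation}\label{eqn:T}
 T(s)=\prod_{l=1}^n\frac{\sin\pi(s-a_l)}{\sin\pi(s-b_l)}
\end{equation}
on the right, for some $n\ge0$ and $a_l,b_l\in\bbC$.

(iii) The divisor of $\Lambda$ has period $1$ in some left half-plane. So the conditions on poles
in (i) and (ii) may be checked in a single strip.
\end{thm}

By the reflection formula, the factor $T$ amounts to a change of gamma factors.

\subsection{A difference equation}

\subsubsection{The groups $G_d$}
For $1\le d\le m$, let $\check G_d\subset\check G$ be the connected reductive subgroup whose Lie
algebra is the sum of $\operatorname{Lie}\check M$ and the $r_j\oplus r_j^\vee$ with $d\mid j$.
Let $G_d$ be the split group dual to $\check G_d$. Then $M$ is the Levi factor of a maximal
parabolic subgroup of $G_d$, with dual nilradical $\bigoplus_{d\mid j}r_j$. This device for
separating the $r_j$ is taken from \cite{Shahidi,Arthur2}. Replacing $G$ by a suitable $G_d$, we
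assume from now on that $r=r_1$.

Put
\[ g(s)=\Lambda(s)/\Lambda^\vee(1-s). \]
Since $\pi$ is unitary, $\Lambda^\vee(s)=\overline{\Lambda(\bar s)}$. Hence
\begin{equation}\label{eqn:sym}
 g(s)\,\overline{g(1-\bar s)}=1 .
\end{equation}

\begin{prop}\label{prop:diff}
(i) There are rational functions $\mu_p$, finite and nonzero at $0$ and at $\infty$, and a
constant $C\ne0$, such that
\begin{equation}\label{eqn:diff}
 \frac{g(s)}{g(s+1)}=C\prod_p\mu_p(p^{-s}).
\end{equation}

(ii) The meromorphic function $\Lambda(s)/\Lambda(s+1)$ has finite order.
\end{prop}
\begin{proof}
Define $\Lambda_j$, $\Lambda_j^\vee$ and $g_j$ using $r_j$ in place of $r$. Apply the identity
$J^-(s)J(s)=1$ for the group $G_d$, at the parameter $s\varpi$, to a vector that is spherical at
the finite places outside $S$. By \eqref{eqn:GK} and \S\ref{sect:localfacts}(b),(c) we obtain
\[ \prod_{d\mid j}
 \frac{\Lambda_j(js)}{\Lambda_j(1+js)}\cdot\frac{\Lambda_j^\vee(-js)}{\Lambda_j^\vee(1-js)}
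 =C_d\prod_{v\in S}\mu_{d,v}(s), \]
where $C_d\ne0$ and $\mu_{d,v}$ is the function $\mu_v$ for $G_d$. The factor indexed by $j$ on
the left equals $g_j(js)/g_j(js+1)$. Raise this identity to the power given by the M\"obius
function of $d$, and multiply over $1\le d\le m$. Only the factor with $j=1$ survives on the
left. Grouping the places above each $p$ on the right gives (i).

By \eqref{eqn:GK} and \S\ref{sect:localfacts}(b),(c), the function
$\prod_{d\mid j}\Lambda_j(js)/\Lambda_j(1+js)$ is a nonzero matrix coefficient of $J(s)$ for
$G_d$, divided by rational functions of $s$ and of the $q_v^{-s/N}$. So it has finite order by
\S\ref{sect:global}. The same M\"obius inversion gives (ii).
\end{proof}

The next lemma supplies the growth estimate that we need. M\"uller's theorem is used for a
similar purpose in \cite{GL}.

\begin{lem}\label{lem:growth}
Let $f\ne0$ be a meromorphic function of finite order. Suppose that $h=g/f$ has no zeros or poles
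and that $h(s+1)/h(s)$ is constant. Then $h(s)=\epsilon e^{bs}$ for some $\epsilon,b\in\bbC$.
\end{lem}
\begin{proof}
After multiplying $f$ by an exponential, we may assume that $h$ has period $1$. For large $n$,
the functions $L^S(s+n,\pi,r)^{\pm1}$ are bounded on the strip $0\le\re s\le1$. By
Proposition~\ref{prop:diff}(ii), the quotient $\Lambda(s)/L^S(s+n,\pi,r)$ has finite order. The
analogous statements hold for $\Lambda^\vee(1-s)$. So on this strip $h$ is the product of a
meromorphic function of finite order and a function bounded away from $0$ and $\infty$.

By the minimum modulus estimate for functions of finite order, there are a constant $B$ and a
sequence $t_k\to\infty$ such that $u=\log|h|$ satisfies
\[ |u(x\pm it_k)|\le t_k^B\qquad(0\le x\le1). \]
The function $u(x+it)$ is harmonic and has period $1$ in $x$. For $l\ne0$, its $l$-th Fourier
coefficient is a linear combination of $e^{2\pi lt}$ and $e^{-2\pi lt}$, so it vanishes by the
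above bound. Thus $u$ is an affine function of $t$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FE}]
Let $D(s)$ and $D_p(s)$ be the orders of vanishing at $s$ of $g$ and of $\mu_p(p^{-s})$. The
function $D_p$ is supported in a vertical strip and has period $\tau_p=2\pi i/\log p$. Its sum
over $\bbC/\tau_p\bbZ$ is zero, because $\mu_p$ has no zero or pole at $0$ and $\infty$. From
\eqref{eqn:diff} and \eqref{eqn:sym} we get
\begin{equation}\label{eqn:div}
 D(s)-D(s+1)=\sum_pD_p(s),\qquad D(1-\bar s)=-D(s).
\end{equation}
Hence there are functions $D_-$ and $D_+$ on $\bbC/\bbZ$ that agree with $D$ for $\re s\ll0$ and
for $\re s\gg0$, respectively. They satisfy
\begin{equation}\label{eqn:pm}
 D_+(s)=-D_-(-\bar s),\qquad D_--D_+=\sum_pd_p,\qquad
 \text{where }d_p(s)=\sum_{n\in\bbZ}D_p(s+n).
\end{equation}
For $\re s\ll0$ the function $\Lambda^\vee(1-s)$ has no zeros or poles, so $D_-$ is the divisor
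of $\Lambda$ there. This proves (iii). Rational functions of $p^{-s}$ have no poles for
$\re s\ll0$ either, so the `if' directions of (i) and (ii) follow as well.

Now assume the condition on poles in (ii), which is implied by the one in (i). It says that
$D_-\ge0$ outside a finite subset of $\bbC/\bbZ$. By \eqref{eqn:pm}, we have $D_+\le0$ and
$\sum_pd_p\ge0$ outside a finite subset.

We claim that $d_p=0$ for every $p$. Fix $s$ and consider the points $s+n\tau_p$ with
$n\in\bbZ$. The function $d_p$ is constant on them. For $p'\ne p$, the support of $d_{p'}$ is a
finite union of cosets of $\bbZ+\tau_{p'}\bbZ$. Each coset contains at most one of our points,
because $\log p/\log p'$ is irrational. Taking $n$ large, we find that $d_p(s)\ge0$. But the sum
of $d_p$ over $\bbC/(\bbZ+\tau_p\bbZ)$ is zero. This proves the claim.

It follows that $D_-=D_+$. This function is both $\ge0$ and $\le0$ outside a finite subset of
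$\bbC/\bbZ$, so it has finite support. Its sum is zero by the first equation in \eqref{eqn:pm}.
Hence it is the divisor of a function $T$ of the form \eqref{eqn:T}. Under the condition in (i),
the inequalities $D_-\ge0$ and $D_+\le0$ hold everywhere, and we take $T=1$.

The claim also shows that $\sum_{n\ge0}D_p(s+n)$ is supported in a vertical strip. As it has
period $\tau_p$, it is the divisor of $\gamma_p(p^{-s})$ for some rational function $\gamma_p$.
The rational function $\mu_p(z)\gamma_p(z/p)/\gamma_p(z)$ has no zeros or poles, including at $0$
and $\infty$. So it is constant. Put
\[ h(s)=\frac{g(s)}{T(s)\prod_p\gamma_p(p^{-s})} . \]
By \eqref{eqn:diff}, the quotient $h(s+1)/h(s)$ is constant. By the choice of $T$, the function
$h$ has no zeros or poles for $\re s\ll0$, and hence none at all. Lemma~\ref{lem:growth} gives
$h(s)=\epsilon e^{bs}$.

It remains to show that $b$ is real. By \eqref{eqn:sym} we have $|g|=1$ on the line $s=1/2+it$.
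On this line $|T|$ has a finite nonzero limit as $t\to+\infty$. By recurrence of
$t\mapsto(p^{it})_p$, the product $\prod_p\gamma_p(p^{-s})$ has a finite nonzero limit along some
sequence $t\to+\infty$. So the same is true of $e^{-t\im b}$, and $\im b=0$.
\end{proof}

\begin{rem}
The factors $\gamma_p$ are local. Up to a monomial, $\gamma_p$ is determined by the Plancherel
functions $\mu_{d,v}$ of the representations $\pi_v$ with $v\in S$ above $p$.
\end{rem}

\begin{cor}\label{cor:RH}
Suppose that $\pi$ is unramified at all finite places, and take $S=\emptyset$. Suppose that the
divisor of $\Lambda$ in the strip $0\le\re s\le1$ is invariant under $s\mapsto1-\bar s$. This
holds, for instance, if $\Lambda$ has no poles in the strip and all its zeros there have real
part $1/2$. Then $\Lambda(s)=\epsilon A^s\Lambda^\vee(1-s)$ for some $\epsilon\in\bbC^\times$ and
$A>0$.
\end{cor}
\begin{proof}
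The hypothesis says that $D=0$ on the strip. By \eqref{eqn:div}, the function $D$ has period $1$,
so it vanishes identically. Hence $\Lambda$ is holomorphic in a left half-plane, and
Theorem~\ref{thm:FE}(i) applies.
\end{proof}

\subsection{Passing to a larger group}\label{sect:larger}
Corollary~\ref{cor:quotient} constrains the poles of $L$-functions in the region $\re s<0$. We
apply it to a Levi subgroup with an extra factor of type $A_{k-1}$, on which $\sigma$ is trivial.
The Satake parameter of that factor has eigenvalues $q_v^{(k-1)/2},\dots,q_v^{-(k-1)/2}$, so the
quotients in \eqref{eqn:GK} telescope. Below, $\pi$ is normalized to be trivial on the real split
component of the center.

\subsubsection{The general linear group}
Let $\pi$ be a cuspidal representation of $\GL_n(\bbA)$. Take $G=\GL_{k+n}$,
$M=\GL_k\times\GL_n$ and $\sigma=1\otimes\pi$. After replacing $\pi$ by its contragredient if
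necessary and putting $z=s-(k-1)/2$, the quotient in Corollary~\ref{cor:quotient} becomes
\[ L^S(z,\pi)/L^S(z+k,\pi). \]
It is therefore holomorphic at non-real $z$ with $\re z>-(k-1)/2$. Taking $k$ large, we see that
$L^S(z,\pi)$ has no non-real poles at all. Theorem~\ref{thm:FE}(ii) then gives a functional
equation. A more precise result is of course known \cite{GJ}, but the present argument uses only
constant terms.

\subsubsection{The group $E_6$}
Let $G$ be the split group of type $E_8$, and let $M$ have type $A_1\times E_6$. The quotient of
$M$ by its normal subgroup $\SL_2$ is the similitude group
$H=(E_6^{\mathrm{sc}}\times\mathbb G_m)/\mu_3$. Under $\check H\times\SL_2$ we have
\[ r_1=\rho\otimes\bbC^2,\qquad r_2=\rho',\qquad r_3=\omega\otimes\bbC^2 . \]
Here $\rho$ and $\rho'$ are the irreducible $27$-dimensional representations of $\check H$ on
which its center acts with weights $1$ and $2$, and $\omega$ is the character of weight $3$.

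\begin{cor}\label{cor:E6}
For every cuspidal representation $\pi$ of $H(\bbA)$, normalized as above, the product
\[ L^S(z,\pi,\rho)\,L^S(2z+1,\pi,\rho')\,L^S(3z+1,\pi,\omega) \]
is holomorphic at every non-real $z$ with $\re z>-1/2$.
\end{cor}
\begin{proof}
The map $M(\bbA)\to H(\bbA)$ is surjective, and $\SL_2(F)\backslash\SL_2(\bbA)$ has finite volume.
So $\pi$ pulls back to an irreducible representation $\sigma$ in the discrete spectrum of $M$.
With $z=s-1/2$, the quotient in Corollary~\ref{cor:quotient} is the product in the statement
divided by
\[ L^S(z+2,\pi,\rho)\,L^S(2z+2,\pi,\rho')\,L^S(3z+3,\pi,\omega). \]
It suffices to show that this denominator is holomorphic at the points in question. The last
factor is a Hecke $L$-function in its region of absolute convergence. The group $H$ is a Levi
subgroup of both the simply connected and the adjoint group of type $E_7$, with dual nilradicals
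$\rho$ and $\rho'$, respectively. So the first two factors are holomorphic there by the case
$m=1$ of Corollary~\ref{cor:quotient}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arthur} J.~Arthur, \emph{Intertwining operators and residues I. Weighted characters},
J. Funct. Anal. \textbf{84} (1989).

\bibitem{Arthur2} J.~Arthur, \emph{Endoscopic $L$-functions and a combinatorial identity},
Canad. J. Math. \textbf{51} (1999).

\bibitem{BL} J.~Bernstein and E.~Lapid, \emph{On the meromorphic continuation of Eisenstein
series}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{BNS} A.~Bouthier, B.~C.~Ng\^o, and Y.~Sakellaridis, \emph{On the formal arc space of a
reductive monoid}, Amer. J. Math. \textbf{138} (2016); erratum, \textbf{139} (2017).

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series},
Invent. Math. \textbf{150} (2002).

\bibitem{BK1} A.~Braverman and D.~Kazhdan, \emph{$\gamma$-functions of representations and
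lifting}, Geom. Funct. Anal., Special Volume, Part I (2000).

\bibitem{BK2} A.~Braverman and D.~Kazhdan, \emph{Normalized intertwining operators and nilpotent
elements in the Langlands dual group}, Mosc. Math. J. \textbf{2} (2002).

\bibitem{Brenner} E.~Brenner, \emph{Notes on analytic properties of residual Eisenstein
series, I}, arXiv:0908.3667.

\bibitem{CFK} Y.~Cai, S.~Friedberg, and E.~Kaplan, \emph{The generalized doubling method: local
theory}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem{Franke} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces},
Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998).

\bibitem{GL} S.~Gelbart and E.~Lapid, \emph{Lower bounds for $L$-functions at the edge of the
critical strip}, Amer. J. Math. \textbf{128} (2006).

\bibitem{GJ} R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras},
Lecture Notes in Math. \textbf{260}, Springer, 1972.

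\bibitem{HS} M.~Hanzer and G.~Savin, \emph{Eisenstein series arising from Jordan algebras},
arXiv:1802.06904.

\bibitem{Hegde} D.~G.~Hegde, \emph{Poles of unramified degenerate Eisenstein series},
arXiv:2401.13093.

\bibitem{KR} S.~Kudla and S.~Rallis, \emph{Poles of Eisenstein series and $L$-functions},
Festschrift in honor of I.~I.~Piatetski-Shapiro, Part II, Israel Math. Conf. Proc. \textbf{3}
(1990).

\bibitem{Euler} R.~P.~Langlands, \emph{Euler products}, Yale University Press, 1971.

\bibitem{Langlands} R.~P.~Langlands, \emph{On the functional equations satisfied by Eisenstein
series}, Lecture Notes in Math. \textbf{544}, Springer, 1976.

\bibitem{Lapid} E.~Lapid, \emph{Some perspectives on Eisenstein series}, arXiv:2204.02914.

\bibitem{MWGL} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$},
Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein
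series}, Cambridge Tracts in Math. \textbf{113}, 1995.

\bibitem{Muller} W.~M\"uller, \emph{The trace class conjecture in the theory of automorphic
forms}, Ann. of Math. \textbf{130} (1989).

\bibitem{Shahidi} F.~Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures;
complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990).

\bibitem{Silberger} A.~Silberger, \emph{Special representations of reductive $p$-adic groups are
not integrable}, Ann. of Math. \textbf{111} (1980).

\bibitem{Waldspurger} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes
$p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

\bibitem{Wang} J.~Wang, \emph{On the reductive monoid associated to a parabolic subgroup},
arXiv preprint, 2016.

\end{thebibliography}

\end{document}
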